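\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\mathcal S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sV}{\mathsf V}
\newcommand{\sa}{\mathsf a}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title[Blow-up for the Navier-Stokes-Maxwell equations]{On the role of the displacement current in the formation of singularities: finite-time blow-up for the Navier-Stokes-Maxwell equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
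We prove that the three-dimensional incompressible Navier-Stokes-Maxwell equations with Ohm's law develop singularities in finite time. There is no external force, and the physical constants are arbitrary. The fluid is initially at rest, while the initial electromagnetic field is smooth, compactly supported and of arbitrarily small energy.

\noindent
The singularity is produced by electromagnetic waves, hence by the displacement current. In a frame travelling at the speed of light, a polarised pulse acts on the fluid as an anisotropic porous screen. A nested family of such screens accelerates the flow, and the accelerated flow amplifies the next, much smaller family. The velocity becomes unbounded, although it stays small in $H^1$.
\end{abstract}

\maketitle

\noindent\textbf{2020 Mathematics Subject Classification:} 35B44, 35Q35, 35Q61, 76W05.

\noindent\textbf{Keywords:} Navier-Stokes-Maxwell equations, displacement current, finite-time blow-up, geometric optics.

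\section{Introduction}

Classical magnetohydrodynamics discards the displacement current from Amp\`ere's law, and the magnetic field then diffuses. When this current is retained, as it should be for fast or tenuous plasmas, the field propagates as a wave. Aarach, De Anna, Paicu and Zhu \cite{ADPZ} asked what this change does to the dynamics of a viscous conducting fluid. From the two-dimensional equations, supplemented with Cattaneo's law, they derived a boundary-layer system and solved it globally for small analytic data. They suggested that the displacement current may help to stabilise that system.

This paper concerns the same question for the full equations in three dimensions, without Cattaneo's law. We show that there the displacement current creates singularities. In dimensionless form, the Navier-Stokes-Maxwell equations read
\begin{equation}\label{NSM}
\left\{\begin{aligned}
&\pa_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=j\times B,&&\dv u=0,\\
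&\pa_tE-\curl B=-j,&&j=E+u\times B,\\
&\pa_tB+\curl E=0,&&\dv B=0,
\end{aligned}\right.
\qquad (t,x)\in(0,T)\times\R^3,
\end{equation}
with initial conditions $(u,E,B)|_{t=0}=(\bar u,\bar E,\bar B)$.

\subsection{Overview of System \eqref{NSM}}
The unknowns are the velocity $u$, the pressure $p$, the electric field $E$ and the magnetic field $B$. The current $j$ obeys Ohm's law, and $\pa_tE$ is the displacement current. The speed of light equals one. All physical constants reduce to the magnetic Prandtl number $\nu>0$ (cf.~Section \ref{sec:dimless}). As usual in the mathematical literature \cite{M,IK,GIM,AG}, no condition is imposed on $\dv E$. Smooth solutions are unique and dissipate energy:
\[
\frac12\frac{d}{dt}\|(u,E,B)\|_{L^2}^2+\nu\|\nabla u\|_{L^2}^2+\|j\|_{L^2}^2=0.
\]

\subsection{A brief overview of the analysis of the Navier-Stokes-Maxwell equations}
In two dimensions, Masmoudi \cite{M} proved that smooth solutions are global, whatever their size. In three dimensions, Ibrahim and Keraani \cite{IK} and Germain, Ibrahim and Masmoudi \cite{GIM} obtained global solutions for data that are small at the level of $\dot H^{1/2}$, and \cite{GIM} also gives local solutions for large data. Ars\'enio and Gallagher \cite{AG} constructed global weak solutions for velocities of arbitrary energy, under a smallness condition on the electromagnetic field in $\dot H^s$, $s\ge1/2$. We refer to \cite{AS} for the kinetic origin of this family of models, and to \cite{ADPZ,RZ} for thin layers. To our knowledge, it has remained open whether smooth solutions of \eqref{NSM} are always global.

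Singularities are known for several neighbouring problems. Tao \cite{T} obtained blow-up for an averaged Navier-Stokes equation, and C\'ordoba and Mart\'inez-Zoroa \cite{CM} for the forced Euler equations. For the unforced Euler equations we refer to \cite{Z}. Blow-up for the Navier-Stokes equations with a smooth external force is due to a 2026 manuscript of OpenAI, expounded and simplified by Lei and Ren \cite{LR1,LR2}. That result does not settle the question for \eqref{NSM}, in which the force cannot be prescribed. We do not use it.

\subsection{Statement of our result}

\begin{theorem}\label{thm}
Let $\nu>0$ and $\gamma>0$. There exist $T\in(0,\gamma)$ and $\bar E,\bar B\in C_c^\infty(\R^3)$, supported in $\{|x|<\gamma\}$, with
\[
\dv\bar B=0,\qquad \|(\bar E,\bar B)\|_{L^2}<\gamma,
\]
such that the following holds. System \eqref{NSM} with initial data $(0,\bar E,\bar B)$ has a solution $(u,E,B)$ that belongs to $C^\infty([0,T);H^s(\R^3))$ for every $s$, and
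\begin{equation}\label{blow}
\lim_{t\to T}\|u(t)\|_{L^\infty}=\lim_{t\to T}\|B(t)\|_{L^3}=\infty,\qquad \int_0^T\|u(t)\|_{L^\infty}dt=\infty .
\end{equation}
Moreover $\sup_{t<T}\|u(t)\|_{H^1}<\gamma$, and $\sup_{t<T}\|u(t)\|_{L^q}<\infty$ for every $q\in[2,\infty)$.
\end{theorem}

This singularity has no counterpart in the Navier-Stokes equations. For those, a bound in $L^\infty_tH^1_x$ implies regularity, and the integral in \eqref{blow} is always finite \cite{FGT}. In particular, no Prodi-Serrin condition $u\in L^s_tL^q_x$ with $q<\infty$ suffices for the regularity of \eqref{NSM}. Since $\dot H^{1/2}\subset L^3$, the magnetic field also leaves the spaces in which the small-data theory is set.

\begin{rem}
The speed of the fluid exceeds that of light before time $T$. The theorem thus shows that the model, which couples a Galilean fluid to Maxwell's equations, can leave its physical range starting from a fluid at rest. The proof uses the component of $j$ along the direction of propagation. It does not cover the variants of \eqref{NSM} with a solenoidal Ohm's law or an electrostatic force (cf.~\cite{AS}), nor classical MHD.
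\end{rem}

\subsection{Novelties of the construction}
We superpose infinitely many light pulses travelling in the direction $e_3$. In their common frame they form a porous medium at rest, crossed by the wind $w=u-e_3$. Four facts drive the proof.
\begin{itemize}
\item The intensity of a pulse grows at the rate $w_3$. This is the amplification of waves by a fast absorbing medium, known in physics as superradiance \cite{Ze}.
\item The drag of a linearly polarised pulse is anisotropic. A thin ring of light can therefore act as a nozzle and \emph{increase} the horizontal wind at its centre. Nested rings multiply the wind by any factor. This is reminiscent of De Giorgi's unbounded solutions of elliptic systems \cite{DG}.
\item The vertical velocity induced by the horizontal drag vanishes in the plane of the rings and is large just ahead of it. The rings thus amplify the next family without amplifying themselves.
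\item Nothing overtakes light, so a family never meets the faster flows created by its successors. Its errors grow at most at the rate $\sup u_3$, by a ghost weight of Alinhac type \cite{A}, and we place the family where this rate is almost attained.
\end{itemize}
The initial data are smooth because the amplification accumulates over all earlier families, and eventually exceeds every power of the frequency. The general plan of a cascade, in which each scale switches on a tiny seed at the next one, goes back to \cite{T,CM}.

Section \ref{sec:model} describes a single ring. Section \ref{sec:sing} constructs the solution by a fixed-point argument and deduces Theorem \ref{thm} from two propositions. These are proved in Sections \ref{sec:flow} and \ref{sec:maxwell}. The Appendix contains the estimates of the Stokes operator.

\section{Derivation of the reduced model}\label{sec:model}

We write $x=(x_h,x_3)$ and call a vector horizontal if its third component vanishes. From Section \ref{sec:screen} on, the constants $C,c>0$ depend only on $\nu$ and on fixed cut-off functions.

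\subsection{The equations in dimensionless form}\label{sec:dimless}
With density $\rho$, viscosity $\nu_0$, conductivity $\sigma$, permeability $\mu_0$ and speed of light $c$, the equations are
\begin{gather*}
\rho(\pa_tu+u\cdot\nabla u-\nu_0\Delta u)+\nabla p=j\times B,\qquad j=\sigma(E+u\times B),\\
c^{-2}\pa_tE+\mu_0j=\curl B,\qquad \pa_tB+\curl E=0,\qquad \dv u=\dv B=0.
\end{gather*}
Set $l_0=(\mu_0\sigma c)^{-1}$ and $B_0=c\sqrt{\mu_0\rho}$. Measuring $x,t,u,B,E$ in the units $l_0,l_0/c,c,B_0,cB_0$ gives \eqref{NSM} with $\nu=\nu_0\mu_0\sigma$. Theorem \ref{thm} therefore covers all positive values of the physical constants.

From now on we work in the frame moving with velocity $e_3$: each unknown $F(t,x)$ is replaced by $F(t,x+te_3)$. This changes none of the norms in Theorem \ref{thm}. The equations become
\begin{gather}
\pa_tu-\nu\Delta u+\nabla p=j\times B+\pa_3u-u\cdot\nabla u,\qquad \dv u=0,\label{fluid}\\
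(\pa_t-\pa_3)E-\curl B+E+u\times B=0,\qquad(\pa_t-\pa_3)B+\curl E=0.\label{maxwell}
\end{gather}

\subsection{Light pulses as porous screens}
The following formal computation serves only as a guide. Let $w=u-e_3$, and let $(E,B)\approx(a\times e_3,a)\cos(kx_3)$ with $a$ horizontal and $k\gg1$. Then $j\approx(w\times a)\cos(kx_3)$, and geometric optics gives
\[
2\pa_ta=w_3a,\qquad \text{mean value of }j\times B\approx-\tfrac12\big(|a|^2I-a\otimes a\big)w .
\]
At small scales inertia is negligible, so $w$ solves a steady Stokes system with this drag. The drag vanishes in the direction of $a$.

\subsection{A screen that accelerates the flow}\label{sec:screen}
Let $\mathbb P$ be the Leray projector and set
\[
\St f(t)=\int_{-\infty}^te^{\nu(t-s)\Delta}\mathbb Pf(s)\,ds,\qquad G(x)=\frac1{8\pi\nu}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big).
\]
Forces defined for $t>0$ are extended by zero. If $f$ does not depend on $t\in\R$, then $\St f=G*f$. The next lemma is proved in the Appendix.

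\begin{lemma}\label{lem:stokes}
Let $X\in\R^3$, $\ell>0$, $\delta\in(0,1)$ and $\Sigma=\{-\delta\ell\le x_3-X_3\le0\}$. Let $f$ be supported in $\Sigma\cap\{|x_h-X_h|\le\ell\}$, with $|f(t,x)|\le\phi(t)/(\delta\ell^2)$ and $\phi$ bounded. Then:
\begin{enumerate}[(a)]
\item $|\St f(t,x)|\le C\int_0^\infty\min\{\tau^{-1/2},\tau^{-3/2}\}\,\phi(t-\ell^2\tau)\,d\tau\le C\|\phi\|_\infty$.
\item $|\nabla^s\St f(t,x)|\le C\|\phi\|_\infty\,\ell\,|x-X|^{-1-s}$ for $|x-X|\ge4\ell$ and $s=0,1,2$.
\item $|\St f(t,x)-\St f(t',x')|\le C\|\phi\|_\infty\,\ell^{-1/4}\big(|x-x'|+|t-t'|^{1/2}\big)^{1/4}$.
\item On $\Sigma$, the vertical part of $\St(f_1,f_2,0)$ and the horizontal part of $\St(0,0,f_3)$ are bounded by $C\delta^{1/4}\|\phi\|_\infty$.
\end{enumerate}
\end{lemma}

Fix $0\ne\chi\in C_c^\infty((1/2,1))$. For $y\in\R^2$ and $x\in\R^3$ define
\[
b(y)=\chi(|y|)\,(4,\,y_1y_2,\,0),\qquad K=\tfrac12(|b|^2I-b\otimes b),\qquad H(x)=-\int_{\R^2}G\big(x-(y,0)\big)K(y)\,dy .
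\]
Thus $Hz$ is the flow induced, to first order, by a flat screen with drag $K$ in a uniform wind $z$.

\begin{lemma}\label{lem:screen}
The matrix $H$ belongs to $C^{1/4}(\R^3)$ and tends to zero at infinity. Furthermore:
\begin{enumerate}[(a)]
\item $H(0)=\operatorname{diag}(\kappa,-\kappa_2,-\kappa_3)$ with $\kappa,\kappa_2,\kappa_3>0$.
\item $\Pi_*:=\max_{\R^3}H_{31}$ is positive and is attained at a point $x^*$ with $x^*_3>0$.
\item At $x^\circ=(1,0,1)$ we have $\Pi_\circ:=-H_{13}(x^\circ)>0$ and $H_{23}(x^\circ)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion holds because $H$ is a single-layer potential with bounded, compactly supported density. On $\{x_3=0\}$ the entries of $H$ that couple horizontal and vertical directions vanish. The entries $H_{12}(0)$, $H_{21}(0)$ and $H_{23}(x^\circ)$ vanish by parity in $y_2$. Moreover
\begin{align*}
16\pi\nu\,\kappa&=\int\chi^2\,\frac{y_1^2y_2^2}{|y|^3}\big(4-|y|^2-y_1^2\big)dy,&
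16\pi\nu\,\kappa_2&=\int\chi^2\,\frac{16(|y|^2+y_2^2)-4y_1^2y_2^2}{|y|^3}\,dy,\\
16\pi\nu\,\kappa_3&=\int\frac{|b|^2}{|y|}\,dy,&
16\pi\nu\,\Pi_\circ&=\int\frac{(1-y_1)|b|^2}{|x^\circ-(y,0)|^3}\,dy,
\end{align*}
and all four integrals are positive. At infinity $H_{31}(x)=-c\,x_1x_3|x|^{-3}+O(|x|^{-2})$ with $c=(16\pi\nu)^{-1}\int b_2^2$. Hence $H_{31}$ has a positive maximum, attained off the plane $\{x_3=0\}$. Since $G$ and $K$ are even, so is $H$, and (b) follows.
\end{proof}

\section{Singular solutions of System \eqref{NSM}}\label{sec:sing}

\subsection{The cascade of screens}
Throughout, $N$ is a large integer. The constants $C,c$ do not depend on $N$, and all statements are meant for $N$ large enough. For $n\ge N$ set
\[
T=N^{-1/20},\qquad \eps_n=n^{-2},\qquad \Omega_n=e^{n^2},\qquad \delta_n=e^{-n^3},\qquad k_n=e^{n^{10}}.
\]
Stage $n$ of the cascade consists of $m_n$ concentric screens, of strength $\eps_n$ and frequency $k_n$.

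Stage $N$ only sets the fluid in motion, and we take $m_N=1$. Let $\sW_{N+1}=\Pi_\circ\eps_N$ and $\sV_{N+1}=1$. For $n>N$, let $m_n$ be the least integer such that
\[
\sW_{n+1}:=(1+\kappa\eps_n)^{m_n}\sW_n\quad\text{and}\quad\sV_{n+1}:=\Pi_*\eps_n\sW_{n+1}\qquad\text{satisfy}\qquad\sV_{n+1}\ge n^{9.5}\,\sV_n .
\]
The numbers $\sW_n$ and $\sV_n$ are the intended sizes of the horizontal and vertical wind at stage $n$. For $n>N$ the definition gives
\begin{equation}\label{par}
\sV_{n+1}\le2n^{9.5}\sV_n,\qquad n^9\le\sW_{n+1}/\sW_n\le n^{14},\qquad m_n\eps_n\le C\log n .
\end{equation}

The screens are labelled by the pairs $(n,i)$, $1\le i\le m_n$, in lexicographic order. The first has radius $\ell_{N,1}=e^{-N^4}$. Every other radius $\ell_{n,i}$ is $\delta_n$ times the preceding one. By \eqref{par},
\begin{equation}\label{ell}
e^{-n^7}\le\ell_{n,i}\le e^{-n^4/4}.
\end{equation}
The centres are $X_N=0$, $X_{N+1}=\ell_{N,1}x^\circ$, and $X_{n+1}=X_n+\ell_{n,m_n}x^*$ for $n>N$. Their heights $h_n=X_n\cdot e_3$ increase. Fix $\eta\in C_c^\infty((-1,0))$ with $\int\eta^2=1$. With $\ell=\ell_{n,i}$, set
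\begin{gather*}
Q_{n,i}=\big\{\ell/2\le|(x-X_n)_h|\le\ell,\ -\delta_n\ell\le x_3-h_n\le0\big\},\\
\sa_{n,i}(x)=\frac{\sqrt{\eps_n}}{\ell\sqrt{\delta_n}}\;b\Big(\frac{(x-X_n)_h}{\ell}\Big)\,\eta\Big(\frac{x_3-h_n}{\delta_n\ell}\Big),\qquad K_{n,i}=\tfrac12\big(|\sa_{n,i}|^2I-\sa_{n,i}\otimes\sa_{n,i}\big).
\end{gather*}
Let $Q_n=\bigcup_iQ_{n,i}$, $\sa_n=\sum_i\sa_{n,i}$ and $K_n=\sum_iK_{n,i}$. The sets $Q_{n,i}$ are pairwise disjoint, and $Q_n\subset\{x_3\le h_n\}$. All later stages lie within distance $C\delta_{n+1}\ell_{n,m_n}$ of $X_{n+1}$. In particular they lie ahead of the plane $\{x_3=h_n\}$, at distance at least $c\,\ell_{n,m_n}$.

We shall also use the nested time intervals
\[
J_N=J_{N+1}=[\ell_{N,1},T],\qquad J_{n+1}=\big[T-n^{-1/10}\sV_n^{-1},\,T\big]\quad(n>N).
\]
The symbol $o_n$ denotes any quantity bounded by $Ce^{-cn^3}$. It absorbs fixed powers of $n$ and of $\Omega_n$.

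\subsection{The fixed-point problem}
Let $\mathcal X$ be the set of families $((f_{n,i}),g)$ such that $f_{n,i}$ is supported in $[0,T]\times Q_{n,i}$ and
\[
\|f_{n,i}\|_{L^\infty}\le\frac{\Omega_n}{\delta_n\ell_{n,i}^2},\qquad\|g\|_{L^\infty(0,T;H^{-1/16})}\le N^{-4}.
\]
With the product of the weak-$*$ topologies, $\mathcal X$ is convex, compact and metrisable. To an element of $\mathcal X$ we associate
\[
r=\St g,\qquad\Phi_n=\sum_i\St f_{n,i},\qquad u=r+\sum_{n\ge N}\Phi_n,\qquad w=u-e_3 .
\]
Let $\chi_n(x_3)$ be a rescaled cut-off, equal to $1$ for $x_3\le h_n$ and to $0$ for $x_3\ge(h_n+h_{n+1})/2$. The field
\[
u_n=r+\sum_{n'\le n}\Phi_{n'}+\chi_n\sum_{n'>n}\Phi_{n'}
\]
coincides with $u$ on $\{x_3\le h_n\}$. Its last term is $o_n$, by Lemma \ref{lem:stokes}(b).

\begin{lemma}\label{lem:apriori}
For every element of $\mathcal X$ the following bounds hold, uniformly in $t\in[0,T]$.
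\begin{enumerate}[(a)]
\item $|r|\le N^{-4}$ and $|r(t,x)-r(t',x')|\le C(|x-x'|+|t-t'|^{1/2})^{1/4}$.
\item $\|u\|_{H^1}+\|u\cdot\nabla u\|_{L^2}\le N^{-4}/2$, and $u$ is bounded in $L^q$ for each $q\in[2,\infty)$.
\item $\|u_n\|_{H^{15/8}}+\|\pa_tu_n\|_{H^{-1/8}}\le e^{n^8}$.
\item $|u_n(t,x)|\le1+\psi(x_3)$, where $\|\psi\|_{L^2(\R)}\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The heat flow maps $H^{-1/16}$ to $H^{15/8}$ with norm at most $Ct^{-31/32}$. Hence $\|r\|_{H^{15/8}}\le CT^{1/32}N^{-4}$ and $\|\pa_tr\|_{H^{-1/8}}\le CN^{-4}$. By interpolation $r\in C^{1/8}_tH^{13/8}$, and (a) follows from the Sobolev embedding.

Let $f=f_{n,i}$ and $\ell=\ell_{n,i}$. By \eqref{oseen}, the kernel of $e^{\nu t\Delta}\mathbb P$ has norm at most $Ct^{-3/4}$ in $L^2$, and its gradient has norm at most $Ct^{-19/20}$ in $L^{10/7}$. Young's inequality gives
\[
\|\St f\|_{L^2}\le C\Omega_n\ell,\qquad\|\nabla\St f\|_{L^2\cap L^{5/2}}\le C\sup_t\|f\|_{L^{5/4}\cap L^{10/7}}\le C\Omega_n\delta_n^{-1}\ell^{1/10}.
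\]
With Lemma \ref{lem:stokes}(a) we also get $\|\St f\|_{L^q}\le C\Omega_n\ell^{2/q}$. We sum these bounds using \eqref{ell}. Since $\|u\cdot\nabla u\|_{L^2}\le\|u\|_{L^{10}}\|\nabla u\|_{L^{5/2}}$, this gives (b).

In (c), the screens of the stages $n'\le n$ are treated like $r$, because their forces are bounded by $e^{Cn^7}$ in $L^2$. For the later screens we estimate $\chi_n\St f$ in $H^2$ and $\chi_n\pa_t\St f$ in $L^2$. We use the $L^2$ bound above, Lemma \ref{lem:stokes}(b), the identity $\pa_t\St f=\nu\Delta\St f+\mathbb Pf$, and the bound $C|x|^{-3}$ on the kernel of $\mathbb P$. The total is again at most $e^{Cn^7}$.

Finally, (d) holds with $\psi(x_3)=C\sum_{n,i}\Omega_n\min\{1,\ell_{n,i}/|x_3-h_n|\}$, whose norm is at most $C\sum_{n,i}\Omega_n\ell_{n,i}^{1/2}$.
\end{proof}

Next we define the pulses. Their shape is prescribed at time $T$, and their initial data are adapted to $u$. Fix $n$ and write $k=k_n$. Let $\tilde w$ be the convolution of $u_n-e_3$ with a smooth, even, compactly supported mollifier of width $1/k$ in $x$. Set
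\begin{equation}\label{ansatz}
\begin{gathered}
a=\sa_n\exp\Big(-\frac12\int_t^T\tilde w_3\,ds\Big),\qquad\alpha=a\times e_3,\qquad\beta=\dv\alpha-(\tilde w\times a)_3,\\
A=k^{-1}\alpha\sin(kx_3),\qquad\varphi=k^{-2}\beta\cos(kx_3),\\
Z^{\rm app}=(E^{\rm app},B^{\rm app})=\big(-(\pa_t-\pa_3)A+\nabla\varphi,\ \curl A\big).
\end{gathered}
\end{equation}
Let $Z_n=(E_n,B_n)$ be the exact solution of the linear system \eqref{maxwell}, with $u_n$ in place of $u$ and with $Z_n(0)=Z^{\rm app}(0)$. These data are smooth and supported in $Q_n$, and $\dv B_n=0$. Multiplication by $u_n$ is bounded on $H^1$, so $Z_n\in C([0,T];H^1)$. Since signals travel at speed at most one in the original frame,
\begin{equation}\label{support}
\operatorname{supp}Z_n(t)\subset\{x_3\le h_n\}\cap\{|x|\le1\}.
\end{equation}
Therefore $Z_n$ also solves \eqref{maxwell} with $u$ itself.

For $Z=(E,B)$ write $L(Z)=(E+u\times B)\times B$ for the Lorentz force. Define
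\[
D(t,x)=\exp\Big(-\int_t^Tw_3(s,x)\,ds\Big)\quad\text{on the screens},\qquad
g_n=L\Big(\sum_{n'\le n}Z_{n'}\Big)-L\Big(\sum_{n'<n}Z_{n'}\Big)+DK_nw .
\]
Thus $g_n$ is the difference between the force exerted by the $n$-th pulse and the drag $-DK_nw$. In a normed space let $[y]_R=y\min\{1,R/\|y\|\}$. We map $((f_{n,i}),g)$ to
\begin{equation}\label{map}
f^\sharp_{n,i}=-\min\{D,2\}\,K_{n,i}\,[w]_{\Omega_n},\qquad g^\sharp=\pa_3u-u\cdot\nabla u+\sum_{n\ge N}[g_n]_{k_n^{-1/20}} .
\end{equation}
Here $w$ is truncated pointwise, and $g_n$ in the norm of $L^\infty(0,T;H^{-1/16})$.

\begin{lemma}\label{lem:fixed}
The map \eqref{map} has a fixed point in $\mathcal X$.
\end{lemma}

\begin{proof}
The map sends $\mathcal X$ into itself, by Lemma \ref{lem:apriori}(b) and the bound $|K_{n,i}|\le C\eps_n/(\delta_n\ell_{n,i}^2)$. By the Schauder-Tychonoff theorem it remains to check sequential continuity.

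Consider a convergent sequence in $\mathcal X$. The fields $r$ and $\St f_{n,i}$ converge weakly and are equicontinuous, so they converge locally uniformly. By Lemma \ref{lem:stokes}(b), so does each $u_n$. Hence each $f_{n,i}^\sharp$ converges uniformly. By Lemma \ref{lem:apriori}(b), $\pa_3u-\dv(u\otimes u)$ converges weakly-$*$.

For fixed $n$, the data $Z_n(0)$ converge in $C^\infty$. The solutions $Z_n$ are bounded in $C_tH^1$ and, by \eqref{support} and Gronwall's lemma, converge in $C_tL^2$. They therefore converge in $C_tL^4$. It follows that $g_n$ converges strongly in $C_tL^2$, and so its truncation converges too. The series in \eqref{map} converges uniformly on $\mathcal X$, which concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
We fix once and for all a fixed point given by Lemma \ref{lem:fixed}. Set
\[
M_n(t)=\sup_{x\in\R^3}u_n(t,x)\cdot e_3\ge0,\qquad\mu_n(t)=\exp\Big(-\frac12\int_t^TM_n\,ds\Big)\le1 .
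\]
The following two propositions show, among other things, that no truncation in \eqref{map} is active.

\begin{prop}\label{prop:flow}
The velocity has the following properties.
\begin{enumerate}[(a)]
\item $|w|\le\Omega_n$ and $D\le2$ on $[0,T]\times Q_n$, for all $n\ge N$.
\item $\int_0^T\sup_{Q_n}(M_n-w_3)\,dt\le n^{9.6}$, for all $n\ge N$.
\item For each $t<T$, we have $\int_t^T\inf_{Q_n}w_3\,ds\ge n^{10.3}$ for all sufficiently large $n$.
\item $|u|\ge\sW_n/4$ and $D\ge1/2$ on $J_{n+1}\times Q_{n,1}$, for all $n>N+1$.
\end{enumerate}
\end{prop}

The exponents should be compared with $\log k_n=n^{10}$. By (c), the amplification of a pulse exceeds every power of $k_n$. By (b), errors are amplified more than the pulse only by a factor $k_n^{o(1)}$.

\begin{prop}\label{prop:maxwell}
For all $n\ge N$, $t\in[0,T]$ and $s\in\mathbb N$,
\begin{gather}
\|Z_n(t)\|_{H^1}\le k_n^2\,\mu_n(t),\qquad\|Z_n(0)\|_{C^s}\le C_s\,k_n^{2s+2}\mu_n(0),\label{Z1}\\
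\big\|Z_n(t)-D^{1/2}\,(\sa_n\times e_3,\,\sa_n)\cos(k_nx_3)\big\|_{L^4}\le k_n^{-1/9},\label{Z2}\\
\|g_n(t)\|_{H^{-1/16}}\le k_n^{-1/20}.\label{Z3}
\end{gather}
\end{prop}

We assume these propositions for the moment, and set $(E,B)=\sum_nZ_n$.

\smallskip
\noindent\emph{The initial data.} Since $M_n\ge w_3$ on $Q_n$, Proposition \ref{prop:flow}(c) gives, for each $T'<T$ and all large $n$,
\[
\mu_n(t)\le\exp(-n^{10.3}/2)\qquad\text{on }[0,T'].
\]
By \eqref{Z1}, the series $\sum_nZ_n$ converges in $C([0,T'];H^1)$, and at $t=0$ it converges in $C^\infty$. The data $(\bar E,\bar B)=\sum_nZ_n(0)$ are thus smooth and supported in $\{|x|\le C\ell_{N,1}\}$. By \eqref{Z2} and $\|\sa_{n,i}\|_{L^2}^2\le C\ell_{n,i}$, their $L^2$ norm tends to zero as $N\to\infty$. Also $u(0)=0$. Taking $N$ large in terms of $\gamma$ and using Lemma \ref{lem:apriori}(b), we obtain all the upper bounds of the theorem.

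\smallskip
\noindent\emph{The equations.} By Proposition \ref{prop:flow}(a) and \eqref{Z3}, the fixed point satisfies
\[
\sum_if_{n,i}=-DK_nw,\qquad g=\pa_3u-u\cdot\nabla u+\sum_ng_n .
\]
The sum of all the forces telescopes, and on $[0,T']$ we obtain
\[
u=\St\big(L(E,B)+\pa_3u-u\cdot\nabla u\big).
\]
This is \eqref{fluid}. Equations \eqref{maxwell} hold by linearity.

\smallskip
\noindent\emph{Regularity before time $T$.} All spaces in this paragraph are on $[0,T']$. Since $u,E,B\in L^\infty_tH^1$, the right-hand side of \eqref{fluid} lies in $L^\infty_tL^2$, so $u\in L^\infty_tH^{15/8}$. By the product laws in Sobolev spaces, the right-hand side then lies in $L^\infty_tH^{1/2}$, so $u\in L^\infty_tH^2$. Suppose now that $u\in L^\infty_tH^s$ with $s\ge2$. As $H^s$ is an algebra and the data are smooth, the linear system \eqref{maxwell} gives $(E,B)\in L^\infty_tH^s$. The right-hand side of \eqref{fluid} lies in $L^\infty_tH^{s-1}$, and $u\in L^\infty_tH^{s+1/2}$. The solution therefore belongs to every $H^s$, and the equations give smoothness in time.

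\smallskip
\noindent\emph{Blow-up.} The two claims on $u$ in \eqref{blow} follow from Proposition \ref{prop:flow}(c) and (d), because $\sW_n\to\infty$. On $Q_{n,1}$, summing \eqref{Z2} shows that $B$ differs from $D^{1/2}\sa_{n,1}\cos(k_nx_3)$ by at most $1$ in $L^4$. Since $k_n\delta_n\ell_{n,1}\gg1$, Proposition \ref{prop:flow}(d) gives
\[
\|B(t)\|_{L^3}\ge c\,\eps_n^{1/2}\delta_n^{-1/6}-1\qquad\text{for }t\in J_{n+1},\ t<T .
\]
The right-hand side tends to infinity with $n$. This concludes the proof of Theorem \ref{thm}.\qed

\section{Proof of Proposition \ref{prop:flow}}\label{sec:flow}

\subsection{Separation of scales}
The wind seen by the screen $(n,i)$ is the flow due to $r$ and to the preceding screens, evaluated at its centre:
\[
z_{n,i}(t)=(W_{n,i},U_{n,i},v_{n,i})(t):=-e_3+r(t,X_n)+\sum_{(n',i')<(n,i)}\St f_{n',i'}(t,X_n).
\]
We use this definition also for $i=m_n+1$.

Every preceding screen is larger than $(n,i)$ by a factor at least $\delta_n^{-1}$, so Lemma \ref{lem:stokes}(c) controls the variation of its flow. Lemma \ref{lem:apriori}(a) does the same for $r$. Every subsequent screen $(n',i')$ has radius at most $\delta_{n'}\ell_{n,i}$, and its centre is at distance at least $c\,\ell_{n,i}$ from $Q_{n,i}$. Lemma \ref{lem:stokes}(b) therefore applies to it. We obtain, on $[0,T]$,
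\begin{gather}
w=z_{n,i}+\St f_{n,i}+o_n\quad\text{on }Q_{n,i},\qquad|z_{n,i}(t)-z_{n,i}(s)|\le o_n\Big(\frac{|t-s|}{\ell_{n,i}^2}\Big)^{1/8},\label{loc}\\
z_{n+1,1}=z_{n,m_n}+\St f_{n,m_n}(X_{n+1})+o_n=z_{n,1}+\Phi_n(X_{n+1})+o_n .\label{next}
\end{gather}

We first remove the truncation of $w$. Let $\mathcal M\ge1$ be the supremum, over $t$ and $x$, of the modulus of $-e_3+r+\sum_{(n',i')<(n,i)}\St f_{n',i'}$. By \eqref{map}, \eqref{loc} and Lemma \ref{lem:stokes}(a),
\[
\|\St f_{n,i}\|_\infty\le C\eps_n\big(\mathcal M+\|\St f_{n,i}\|_\infty+o_n\big),\qquad\text{hence}\qquad\|\St f_{n,i}\|_\infty\le C\eps_n\mathcal M .
\]
Each screen thus multiplies $\mathcal M$ by at most $1+C\eps_n$, and \eqref{par} gives $\mathcal M\le e^{Cn\log n}$. Consequently
\begin{equation}\label{crude}
|z_{n,i}|+\|\St f_{n,i}\|_\infty+\sup_{Q_{n,i}}|w|\le\Omega_n,\qquad\|\Phi_N\|_\infty\le C\eps_N .
\end{equation}

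\subsection{Estimates related to one screen}
We fix a screen and omit its indices. Set
\[
d(t)=\exp\Big(-\int_t^Tv\,ds\Big),\qquad v^-=\max\{-v,0\}.
\]

\begin{lemma}\label{lem:one}
\begin{enumerate}[(a)]
\item For $t\in[\ell,T]$ we have $\|\St f(t)\|_\infty\le C\eps\,\Omega_n\sup_QD(t)+o_n$.
\item Let $J=[t_0,T]$ with $t_0\ge\ell$, and assume that $\int_Jv^-\le1/2$. Then
\begin{equation}\label{one1}
\int_Jd\,|v|\,dt\le3,\qquad\int_J\sup_Q|w_3-v|\,dt\le C\eps,
\end{equation}
and for $t\in J$ and $x\in\R^3$,
\begin{align}
\St f(t,x)&=\eps d\,H\Big(\frac{x-X}\ell\Big)z+O(\eps^2d\,|z|)+o_n,\label{one2}\\
(\St f)_h(t,X)&=\eps d\,(\kappa W,-\kappa_2U)+O(\eps^2d\,|z_h|)+o_n,\label{one3}\\
(\St f)_3(t,X)&=-\eps d\,\kappa_3v+O(\eps^2d\,|v|)+o_n.\label{one4}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the flow is quasi-static. Write $\hat D=\min\{D,2\}$, so that $f=-\hat DK_{n,i}w$ by \eqref{crude}. Fix $t\ge\ell$. By Lemma \ref{lem:stokes}(a) and a Neumann series, the steady problem
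\begin{equation}\label{steady}
f^*=-\hat D(t)K_{n,i}\big(z(t)+Y\big),\qquad Y=G*f^*,
\end{equation}
has a solution with $\|Y\|_\infty\le C\eps\bar D|z(t)|$, where $\bar D=\sup_Q\hat D(t)$. For $s\le t$ let
\[
\phi(s)=\delta\ell^2\|f(s)-f^*\|_\infty,\qquad\varpi(s)=\Big(1+\frac{t-s}{\ell^2}\Big)^{1/8}.
\]
The function $\hat D$ is Lipschitz in time with constant $2\Omega_n$. Hence \eqref{loc} and Lemma \ref{lem:stokes}(a) give, for $0\le s\le t$,
\[
\phi(s)\le o_n\varpi(s)+C\eps\int_0^\infty\min\{\tau^{-1/2},\tau^{-3/2}\}\,\phi(s-\ell^2\tau)\,d\tau .
\]
The inequality also holds for $s<0$, where $\phi\le C\Omega_n$ and $\varpi\ge\ell^{-1/8}$. Since $\varpi(s-\ell^2\tau)\le\varpi(s)(1+\tau)^{1/8}$, the integral term can be absorbed into $\sup\phi/\varpi$. We get $\phi\le o_n\varpi$, and therefore
\begin{equation}\label{quasi}
\St f(t)=Y+o_n .
\end{equation}
This proves (a).

The matrix $K_{n,i}$ does not couple horizontal and vertical components. By Lemma \ref{lem:stokes}(d), neither does the convolution with $G$ on the slab $\Sigma\supset Q\cup\{X\}$, up to $o_n$. Thus \eqref{steady} gives
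\begin{equation}\label{dec}
|Y_h|\le C\eps\bar D|z_h|+o_n,\qquad|Y_3|\le C\eps\bar D|v|+o_n\qquad\text{on }\Sigma .
\end{equation}

Under the assumption of (b) we have $d\le e^{1/2}$ on $J$. Since $d'=vd$,
\[
\int_Jd\,|v|=\int_Jd'+2\int_Jd\,v^-\le3 .
\]
Let $\xi(t)=\int_t^T\sup_Q|w_3-v|\,ds$. Then $\bar D\le de^{\xi}$, and \eqref{loc}, \eqref{quasi} and \eqref{dec} yield $\xi\le C\eps e^\xi+o_n$ on $J$. As $\xi$ is continuous and $\xi(T)=0$, it follows that $\xi\le C\eps$. This proves \eqref{one1} and shows that $D=d\,(1+O(\eps))<2$ on $J\times Q$.

We now write
\[
f^*=-d\,K_{n,i}z+f',\qquad f'=-(D-d)K_{n,i}z-DK_{n,i}Y .
\]
By \eqref{dec}, the horizontal and vertical parts of $\delta\ell^2f'$ are $O(\eps^2d|z_h|)+o_n$ and $O(\eps^2d|v|)+o_n$, respectively. Moreover
\[
-G*K_{n,i}(x)=\eps\int\eta(s)^2H\Big(\frac{x-X}\ell-\delta se_3\Big)ds=\eps H\Big(\frac{x-X}\ell\Big)+o_n .
\]
Formulas \eqref{one2}--\eqref{one4} follow from \eqref{quasi}, Lemma \ref{lem:stokes}(a), (d) and Lemma \ref{lem:screen}(a).
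\end{proof}

\subsection{Estimates related to one stage}
We prove the following statements by induction on $n>N$.
\begin{itemize}
\item[(H1)] On $J_n$ we have $\frac12\sW_n\le W_{n,1}\le2\sW_n$ and $|U_{n,1}|\le n^{-7/4}W_{n,1}$.
\item[(H2)] If $n=N+1$, then $|v_{n,1}|\le2$ on $[0,T]$. If $n>N+1$, then $\frac14\sV_n\le v_{n,1}\le4\sV_n$ on $J_n$, and $\int_t^Tv_{n,1}\,ds\ge n^9$ for $t\in[0,T]\setminus J_n$.
\end{itemize}
In both cases (H2) implies that $\int_t^Tv_{n,1}\,ds\ge-1$ for all $t\in[0,T]$.

To start, note that $z_{N,1}=-e_3+O(\eps_N^2)$. Lemma \ref{lem:one}(b) applies to the first screen on $J_N$, with $d=1+O(T)$. By \eqref{next}, \eqref{one2} and Lemma \ref{lem:screen}(c),
\begin{equation}\label{start}
W_{N+1,1}=\sW_{N+1}\big(1+O(T)\big),\qquad U_{N+1,1}=O(\eps_N^2)\qquad\text{on }J_{N+1}.
\end{equation}
With \eqref{crude}, this gives (H1) and (H2) for $n=N+1$.

Assume now (H1) and (H2) up to rank $n$. We write $z_i,d_i,\eps,m$ for $z_{n,i},d_{n,i},\eps_n,m_n$, and so on.

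\smallskip
\noindent\emph{Step 1: the vertical wind on $J_n$.} By (H2), $\int_{J_n}v_1^-\le2T$. Whenever Lemma \ref{lem:one}(b) applies to the $i$-th screen on $J_n$, formula \eqref{one4} gives
\begin{equation}\label{vrec}
v_{i+1}=(1-\lambda_i)v_i+o_n,\qquad0\le\lambda_i\le C\eps d_i\le1.
\end{equation}
In particular $v_{i+1}^-\le v_i^-+o_n$ and $|v_{i+1}|\le|v_i|+o_n$. By induction on $i$, the lemma applies to all screens of the stage, and $|v_i|\le5\sV_n$. Let $\Theta=1+\eps\sum_{i\le m}d_i|v_i|$. By \eqref{par}, \eqref{one1} and \eqref{vrec},
\begin{equation}\label{Theta}
|v_i-v_1|\le C\Theta\le C\sV_n\log n,\qquad\int_{J_n}\Theta\,dt+\int_{J_n}\sup_{Q_n}|w_3-v_1|\,dt\le C\log n .
\end{equation}

If $n=N+1$, then $d_i=1+O(T)$ for all $i$. If $n>N+1$, then $v_1\ge0$, and \eqref{vrec} gives $-o_n\le v_m\le v_i+o_n$ for $i\le m$. With \eqref{Theta}, this yields
\begin{equation}\label{dmon}
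d_i\le(1+o_n)d_m\le1+o_n,\qquad d_m\le n^Ce^{-\sV_n(T-t)/4}.
\end{equation}
In both cases we conclude that
\begin{equation}\label{dint}
\int_{J_n}d_m\,dt\le\frac{C\log n}{\sV_n}.
\end{equation}

\smallskip
\noindent\emph{Step 2: earlier times.} We claim that
\begin{equation}\label{early}
\int_{[0,T]\setminus J_n}\sum_i\|\St f_i\|_\infty\,dt=o_n,\qquad\int_0^T\sup_{Q_n}|w_3-v_1|\,dt\le C\log n,\qquad D\le2\ \text{ on }[0,T]\times Q_n .
\end{equation}
On $J_n$ we already know that $D\le e^{1/2+C\eps}$. If $n=N+1$, the set $[0,T]\setminus J_n$ has length $e^{-N^4}$, and the claim follows from \eqref{crude} and \eqref{Theta}.

Let $n>N+1$, and set $\xi(t)=\int_t^T\sup_{Q_n}|w_3-v_1|\,ds$. Suppose that $t\notin J_n$ and $\xi(t)\le n$. By (H2), $D\le e^{n-n^9}$ on $([t,T]\setminus J_n)\times Q_n$. We use Lemma \ref{lem:one}(a) for times larger than $\ell_{n,1}$, and \eqref{crude} for the others. The integral of $\sum_i\|\St f_i\|_\infty$ over $[t,T]\setminus J_n$ is then $o_n$. By \eqref{loc} and \eqref{Theta}, $\xi(t)\le C\log n<n$. By continuity this bound persists down to $t=0$, and \eqref{early} follows.

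\smallskip
\noindent\emph{Step 3: the horizontal wind.} We work on $J_n$ again. As long as $|U_i|\le W_i$ and $W_i\ge\sW_n/4\ge cn^{-2}$, formula \eqref{one3} gives
\[
W_{i+1}=W_i\big(1+\kappa\eps d_i+O(\eps^2)\big),\qquad|U_{i+1}|\le|U_i|+C\eps^2W_i .
\]
Since $m\eps^2\le Cn^{-2}\log n$, both conditions propagate to all $i\le m$, and
\begin{equation}\label{Wmon}
W_i\le(1+n^{-7/4})W_m,\qquad|U_i|\le|U_1|+Cn^{-2}(\log n)W_i\le3n^{-7/4}W_i .
\end{equation}
By Step 1, $d_i\le1+C/\log n$. Hence $W_m\le C\sW_{n+1}$ on $J_n$.

On the smaller interval $J_{n+1}$ we have $d_i=1+O(\sV_n(T-t))=1+O(n^{-1/10})$. In particular $W_m\ge\sW_{n+1}/4\ge|v_m|$ and $W_1\le Cn^{-9}W_m$ there. By \eqref{next} and \eqref{one2}, on $J_{n+1}$,
\begin{gather*}
W_{n+1,1}=W_m\big(1+O(\eps)\big),\qquad|U_{n+1,1}|\le Cn^{-2}(\log n)\,W_m,\\
\log\frac{W_{n+1,1}}{\sW_{n+1}}=\log\frac{W_{n,1}}{\sW_n}+O\Big(\big(\eps_n+\sV_n(T-t)\big)\log n\Big).
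\end{gather*}
We add the last relation to its counterparts for the previous stages, which hold on larger intervals, and we use \eqref{start}. On $J_{n+1}$ this gives
\begin{equation}\label{Wsharp}
\Big|\log\frac{W_{n+1,1}}{\sW_{n+1}}\Big|\le CT+C\sum_{N<n'\le n}\Big(\eps_{n'}+n^{-1/10}\frac{\sV_{n'}}{\sV_n}\Big)\log n'\le\frac1{10}.
\end{equation}
This proves (H1) at rank $n+1$.

\smallskip
\noindent\emph{Step 4: the rate of amplification.} Define $\Gamma_n=\Pi_*\eps d_mW_m$ on $J_n$, and $\Gamma_n=0$ elsewhere. Then $\Gamma_n\ge0$. By \eqref{par}, \eqref{dint} and \eqref{Wsharp},
\begin{equation}\label{Gamma}
\tfrac12\sV_{n+1}\le\Gamma_n\le2\sV_{n+1}\ \text{ on }J_{n+1},\qquad\tfrac12n^{9.4}\le\int_{J_{n+1}}\Gamma_n\,dt\le\int_0^T\Gamma_n\,dt\le Cn^{9.5}\log n .
\end{equation}

Let $t\in J_n$ and $x\in\R^3$. We split the screens contributing to $\Phi_{n,3}(t,x)$ into three groups.
\begin{itemize}
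\item Those with $|x-X_n|\ge\delta_n^{-1/2}\ell_i$ contribute $o_n$, by Lemma \ref{lem:stokes}(b).
\item Those with $|x-X_n|\le\delta_n^{1/2}\ell_i$ form an initial segment $i<i'$. By Lemma \ref{lem:stokes}(c) they contribute $v_{i'}-v_1+o_n=O(\Theta)$.
\item At most one screen remains. By \eqref{one2} and \eqref{Wmon} it contributes
\[
\eps d_iW_i\Big(H_{31}\Big(\frac{x-X_n}{\ell_i}\Big)+O(n^{-7/4})\Big)+O(\Theta).
\]
\end{itemize}
For $x=X_{n+1}$, the remaining screen is the last one and $H_{31}$ takes its maximal value $\Pi_*$. Hence
\begin{equation}\label{atX}
|\Phi_{n,3}(X_{n+1})-\Gamma_n|\le Cn^{-7/4}\Gamma_n+C\Theta\qquad\text{on }J_n .
\end{equation}
For general $x$ and $n>N+1$, the monotonicity in \eqref{dmon} and \eqref{Wmon} gives $\Phi_{n,3}\le(1+Cn^{-7/4})\Gamma_n+C\Theta$. For $n=N+1$ we have $\Phi_{n,3}\le3\Gamma_n+C\Theta$. We integrate these bounds by means of \eqref{Theta}, \eqref{early} and \eqref{Gamma}:
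\begin{gather}
\int_0^T|\Phi_{n,3}(X_{n+1})-\Gamma_n|\,dt\le n^8,\qquad\int_0^T\sup_x\Phi_{n,3}\,dt\le Cn^{9.5}\log n,\label{int1}\\
\int_0^T\Big(\sup_x\Phi_{n,3}-\Phi_{n,3}(X_{n+1})\Big)dt\le n^8\qquad\text{if }n>N+1.\label{int2}
\end{gather}

By \eqref{next}, $v_{n+1,1}=v_{n,1}+\Phi_{n,3}(X_{n+1})+o_n$. On $J_{n+1}$ this quantity lies between $\sV_{n+1}/4$ and $4\sV_{n+1}$, by \eqref{Theta}, \eqref{Gamma} and \eqref{atX}. For $t\notin J_{n+1}$, \eqref{Gamma} and \eqref{int1} give
\[
\int_t^Tv_{n+1,1}\,ds\ge\tfrac12n^{9.4}-n^8-2\ge(n+1)^9 .
\]
This is (H2) at rank $n+1$, and the induction is complete.

\subsection{Conclusion of the proof}
For $n=N$, parts (a) and (b) of Proposition \ref{prop:flow} follow from \eqref{crude}, since $|u_N|\le1$. Let $n>N$. Part (a) is contained in \eqref{crude} and \eqref{early}. From the definition of $u_n$, and by iterating \eqref{next},
\[
M_n\le1+\sum_{n'\le n}\sup_x\Phi_{n',3},\qquad v_{n,1}=\sum_{n'<n}\Phi_{n',3}(X_{n'+1})+O(1).
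\]
We subtract and integrate. Stage $N$ is estimated by \eqref{crude}, stages $N+1$ and $n$ by \eqref{int1}, and all others by \eqref{int2}. Together with \eqref{early}, this gives
\[
\int_0^T\sup_{Q_n}(M_n-w_3)\,dt\le Cn^{9.5}\log n+\sum_{n'<n}(n')^8\le n^{9.6},
\]
which is (b).

Given $t<T$, choose $n_0>N$ with $J_{n_0+1}\subset[t,T]$. By \eqref{early}, \eqref{Gamma} and \eqref{int1},
\[
\int_t^T\inf_{Q_n}w_3\,ds\ge\frac12\sum_{n_0\le n'<n}(n')^{9.4}-Cn^9,
\]
and (c) follows. Finally, let $n>N+1$. On $J_{n+1}\times Q_{n,1}$, Lemma \ref{lem:one} gives $w=z_{n,1}+O(\eps_n\sW_n)$ and $D=1+O(n^{-1/10})$. With (H1), this proves (d).\qed

\section{Proof of Proposition \ref{prop:maxwell}}\label{sec:maxwell}

We fix $n$ and write $k=k_n$ and $\mu=\mu_n$. The notation $F\lesssim F'$ means that $F\le\exp(Cn^{9.6})F'$. For $N$ large, this factor is smaller than any prescribed positive power of $k$.

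\subsection{The growth rate of Maxwell's equations}
The usual energy estimate bounds the growth by $\sup|u_n|$. This is too large, because the horizontal wind dominates the vertical one. The following lemma shows that only the vertical velocity matters.

\begin{lemma}\label{lem:ghost}
Let $Z=(E,B)\in C_tL^2$ solve \eqref{maxwell} with $u_n$ in place of $u$. Then, for $0\le s\le t\le T$,
\[
\|Z(t)\|_{L^2}\le C\,\frac{\mu(t)}{\mu(s)}\,\|Z(s)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By density we may assume that $Z\in C_tH^1$. Let $\mathcal E=\frac12|Z|^2$ and $\mathcal P=E\times B$, so that $|\mathcal P|\le\mathcal E$. Poynting's identity reads
\[
(\pa_t-\pa_3)\mathcal E+\dv\mathcal P=-|E|^2+u_n\cdot\mathcal P .
\]
We have $|\mathcal P-\mathcal Ee_3|^2\le2\mathcal E(\mathcal E-\mathcal P_3)$. With $\psi$ as in Lemma \ref{lem:apriori}(d), it follows that
\[
u_n\cdot\mathcal P\le M_n\mathcal E+(1+\psi)\,|\mathcal P-\mathcal Ee_3|\le(M_n+3)\mathcal E+\psi^2(\mathcal E-\mathcal P_3).
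\]
We multiply Poynting's identity by the weight $\omega(x_3)=\exp\int_{-\infty}^{x_3}\psi^2$, which takes values in $[1,e]$, and integrate. The flux terms produce $\int\omega\psi^2(\mathcal E-\mathcal P_3)$ on the left-hand side, and this cancels the last term above. Hence $\frac d{dt}\int\omega\mathcal E\le(M_n+3)\int\omega\mathcal E$, and Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Estimates of the residual}
By Lemma \ref{lem:apriori}(c) and the embedding $H^{15/8}\subset W^{1,4}\cap C^{3/8}$, the following bounds hold on $Q_n$:
\begin{equation}\label{moll}
\begin{gathered}
\|\tilde w-w\|_{L^\infty}\lesssim k^{-3/8},\qquad k\|\tilde w-w\|_{L^2}+\|\nabla(\tilde w-w)\|_{L^2}\lesssim k^{-7/8},\qquad\|\nabla\tilde w\|_{L^4}\lesssim1,\\
\|\nabla^s\tilde w\|_{L^\infty}\lesssim C_sk^s,\qquad\|\nabla^{s+2}\tilde w\|_{L^2}+\|\nabla^s\pa_t\tilde w\|_{L^2}\lesssim C_sk^{s+1/8}\qquad(s\ge0).
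\end{gathered}
\end{equation}
Together with Proposition \ref{prop:flow}(b), they give
\begin{equation}\label{env}
\exp\Big(-\frac12\int_t^T\tilde w_3\,ds\Big)=D^{1/2}\big(1+O(k^{-1/4})\big)\lesssim\mu(t)\qquad\text{on }Q_n .
\end{equation}
Each spatial derivative of the expressions in \eqref{ansatz} costs at most a factor $C_sk^2$ in $L^\infty$. This proves the second bound in \eqref{Z1}. From \eqref{moll} and \eqref{env} we also get
\begin{equation}\label{app}
\|Z^{\rm app}\|_{H^1}\lesssim k\mu,\qquad\|Z^{\rm app}-(\alpha,a)\cos(kx_3)\|_{L^4}\lesssim k^{-1/2}.
\end{equation}

The field $Z^{\rm app}$ satisfies the second equation of \eqref{maxwell} exactly. Its residual in the first one is
\[
R=(-\pa_t^2+2\pa_t\pa_3+\pa_1^2+\pa_2^2)A-\nabla\dv A+(\pa_t-\pa_3)\nabla\varphi+E^{\rm app}+u_n\times B^{\rm app}.
\]
Since $\alpha$ is horizontal, $R$ contains no positive power of $k$. The terms of order $k^0$ are
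\[
\big(2\pa_t\alpha-(\dv\alpha)e_3+\beta e_3+\alpha+u_n\times a\big)\cos(kx_3)=(w-\tilde w)\times a\,\cos(kx_3).
\]
Here we used the definition of $\beta$ and the identities
\[
2\pa_t\alpha=\tilde w_3\alpha,\qquad\alpha+u_n\times a=w\times a,\qquad\tilde w\times a=-\tilde w_3\alpha+(\tilde w\times a)_3e_3 .
\]
Up to a factor $\cos(kx_3)$ or $\sin(kx_3)$, the other terms of $R$ have the form
\[
k^{-1}\pa_{t,x}^{\le2}\alpha,\qquad k^{-1}u_n\nabla\alpha,\qquad k^{-1}\pa_{t,x}^{\le1}\beta,\qquad k^{-2}\nabla\pa_{t,x}^{\le1}\beta .
\]

To estimate them, assign the order $s$ to $\nabla^s\tilde w$ and to its time integral, and the order $s+2$ to $\nabla^s\pa_t\tilde w$. Assign the orders $0$ and $1$ to $u_n$ and $\nabla u_n$. Each of the terms above, and $k^{-1}$ times its gradient, is a sum of terms made of four factors: the exponential in \eqref{env}, a derivative of $\sa_n$ of bounded order, a power $k^{1-q}$ with $q\ge2$, and a product of total order at most $q$. Such a product contains at most one time derivative of $\tilde w$.

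The $L^2(Q_n)$ norm of the product is $\lesssim k^{q-15/8}$. Indeed, if it has a factor of order at least two, we put one such factor in $L^2$, choosing the time derivative if there is one, and the others in $L^\infty$. Otherwise we put up to two factors of order one in $L^4$, including $\nabla u_n$ if it occurs, and the others in $L^\infty$. The derivatives of $\sa_n$ are $\lesssim1$ by \eqref{ell}. The term of order $k^0$ is controlled directly by \eqref{moll}. We conclude that
\begin{equation}\label{res}
\|R(t)\|_{L^2}+k^{-1}\|\nabla R(t)\|_{L^2}\lesssim k^{-7/8}\mu(t).
\end{equation}

The error $Z'=Z_n-Z^{\rm app}$ vanishes at $t=0$ and solves \eqref{maxwell} with the source $(-R,0)$. Let $y_s=\sup_t\mu(t)^{-1}\|\nabla^sZ'(t)\|_{L^2}$ for $s=0,1$. Lemma \ref{lem:ghost}, Duhamel's formula and \eqref{res} give $y_0\lesssim k^{-7/8}$. Differentiating the system produces an additional source, which is bounded in $L^2$ by
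\[
\|\nabla u_n\|_{L^4}\|Z'\|_{L^4}\lesssim\|Z'\|_{L^2}^{1/4}\|\nabla Z'\|_{L^2}^{3/4}.
\]
Hence $y_1\lesssim k^{1/8}+y_0^{1/4}y_1^{3/4}$, and Young's inequality gives $y_1\lesssim k^{1/8}$. Therefore
\[
\|Z'(t)\|_{H^1}\lesssim k^{1/8}\mu(t),\qquad\|Z'(t)\|_{L^4}\le Cy_0^{1/4}y_1^{3/4}\lesssim k^{-1/8}.
\]
With \eqref{env} and \eqref{app}, this proves \eqref{Z1} and \eqref{Z2}.

\subsection{Estimates of the Lorentz force}
Let $Z_n^0=D^{1/2}(\sa_n\times e_3,\sa_n)\cos(kx_3)$ and $Z_{<n}=\sum_{n'<n}Z_{n'}$. By \eqref{Z2} and \eqref{ell}, both fields are $\lesssim1$ in $L^4$. On $\{x_3\le h_n\}$ we have $|u|\lesssim1$. Replacing $Z_n$ by $Z_n^0$ in the definition of $g_n$ thus produces an error $\lesssim k^{-1/9}$ in $L^2$.

By \eqref{support}, the supports of $Z_n^0$ and $Z_{<n}$ are disjoint. Hence
\[
L(Z_{<n}+Z_n^0)-L(Z_{<n})=D\,(w\times\sa_n)\times\sa_n\cos^2(kx_3)=-DK_nw\,\big(1+\cos(2kx_3)\big),
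\]
and so
\[
\|g_n+DK_nw\cos(2kx_3)\|_{L^2}\lesssim k^{-1/9}.
\]
Finally, $\|DK_nw\|_{H^1}\lesssim1$. An integration by parts in $x_3$ shows that $DK_nw\cos(2kx_3)$ is $\lesssim k^{-1}$ in $H^{-1}$. By interpolation with $L^2$, it is $\lesssim k^{-1/16}$ in $H^{-1/16}$. This gives \eqref{Z3} and concludes the proof of Proposition \ref{prop:maxwell}.\qed

\appendix
\section{The Stokes flow of a thin layer of force}

We prove Lemma \ref{lem:stokes}. The Oseen kernel $\mathcal O(t,x)$ of $e^{\nu t\Delta}\mathbb P$ solves the heat equation and satisfies the classical bounds (cf.~\cite[Chapter 11]{L})
\begin{equation}\label{oseen}
|\nabla^s\mathcal O(t,x)|\le C_s\big(\sqrt t+|x|\big)^{-3-s},\qquad t>0.
\end{equation}
By translation and parabolic scaling we may assume that $X=0$ and $\ell=1$. Then $\St f$ is the average over $\zeta\in[-\delta,0]$ of the single-layer potentials
\[
S_\zeta(t,x)=\int_0^\infty\!\!\int_{|y|\le1}\mathcal O\big(\tau,x-(y,\zeta)\big)F_\zeta(t-\tau,y)\,dy\,d\tau,\qquad F_\zeta(t,y)=\delta f(t,y,\zeta),
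\]
where $|F_\zeta(t,y)|\le\phi(t)$. From \eqref{oseen},
\begin{equation}\label{layer}
\int_{|y|\le1}\big|\nabla^s\mathcal O\big(\tau,x-(y,\zeta)\big)\big|\,dy\le C\tau^{-s/2}\min\{\tau^{-1/2},\tau^{-3/2}\},\qquad s=0,1,2 .
\end{equation}
The case $s=0$ gives (a). Integrating \eqref{oseen} in time gives (b).

For (c), let $\varrho=|x-x'|+|t-t'|^{1/2}$. By (a) we may assume that $\varrho\le1/4$ and $t'\le t$. By \eqref{layer}, the force acting after time $t-4\varrho^2$ contributes at most $C\varrho\|\phi\|_\infty$ to each of $S_\zeta(t,x)$ and $S_\zeta(t',x')$. For the earlier force we apply the mean value theorem to the kernel, using $\pa_t\mathcal O=\nu\Delta\mathcal O$. Its contribution to the difference is at most
\[
C\varrho\,\|\phi\|_\infty\int_{4\varrho^2}^\infty\min\{\tau^{-1},\tau^{-2}\}\,d\tau\le C\varrho^{1/4}\|\phi\|_\infty .
\]
Thus (c) holds for each $S_\zeta$, and hence for $\St f$.

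The entries of $\mathcal O$ that couple horizontal and vertical components are odd in $x_3$. The corresponding parts of $S_\zeta$ therefore vanish on the plane $\{x_3=\zeta\}$. Every point of $\Sigma$ lies within distance $\delta$ of this plane, so (d) follows from the H\"older estimate for $S_\zeta$.\qed

\end{document}
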